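\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\rel}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Met}{\operatorname{Met}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\divf}{\operatorname{div}_f}
\newcommand{\Lie}{\mathcal L}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\TT}{\mathcal T}
\newcommand{\RR}{\mathcal R}
\newcommand{\LL}{\mathbf L}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\begin{document}
\title{Linear stability of generic Type I singularities\\ of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We investigate which shrinking solitons can model the first singularity of the Ricci flow of a generic metric on a closed manifold. We prove in every dimension that, for a residual set of initial metrics, a Type I singularity can be modelled on a shrinker $N\times\rel^k$, with $k$ maximal, only if $N$ is linearly stable. No assumption is made on the ends of $N$, and for compact singularity models the Type I hypothesis is not needed. More generally, a generic $d$-parameter family of initial metrics only produces Type I models of index at most $d$. The starting point is the density of the range of the linearized evolution operator in DeTurck gauge, which Jakob established for the M\"obius-invariant Willmore flow. We combine it with a growth estimate for the difference of two singular Ricci flows and with a dimension count.
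\end{abstract}

MSC-codes: 53E20, 53C25, 35B44, 35K45, 58J35

\section{Introduction and state of the art}

Let $M$ be a closed connected $n$-manifold, and let $\Met(M)$ be the space of its Riemannian metrics with the $C^\infty$-topology. For $g\in\Met(M)$ we consider the maximal solution of
\begin{equation}\label{RF}
\partial_t g(t)=-2\Ric_{g(t)},\qquad g(0)=g,\qquad t\in[0,T(g)).
\end{equation}
We call $g$ \emph{of Type I} if $T=T(g)$ is finite and $(T-t)|\Rm_{g(t)}|$ is bounded. Put $g^\tau:=\tau^{-1}g(T-\tau)$. For $x\in M$ let $\Omega(g,x)$ be the set of all smooth pointed Cheeger--Gromov limits of sequences $(M,g^{\tau_j},x)$ with $\tau_j\to0$. By Naber \cite{Nab} and Enders, M\"uller and Topping \cite{EMT}, the limits at a singular point of a Type I flow are \emph{shrinkers}. By this we always mean complete, connected, non-flat manifolds $(S,\bar g)$ of bounded curvature, with a function $f$ satisfying
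\begin{equation}\label{soliton}
\Ric+\nabla^2f=\tfrac12\bar g,\qquad \operatorname{Scal}+|\nabla f|^2=f .
\end{equation}
We say that $g$ is \emph{modelled on $S$ at $x$} if $g$ is of Type I and every element of $\Omega(g,x)$ is isometric to $(S,\bar g)$, disregarding base points. It is known that a single limit determines all the others if it is compact \cite{CMZ}, a round cylinder \cite{CM} or asymptotically conical \cite{LYZ}; see also \cite{Li}.

Every shrinker splits as $S=N\times\rel^k$, where $N$ is a shrinker without Euclidean factor and $f=f_N+|y|^2/4$. Here $y:S\to\rel^k$ is the projection. The functions on $S$ with vanishing Hessian are exactly the affine functions of $y$. We set
$$
\Delta_f:=\Delta-\nabla_{\nabla f},\qquad \divf h:=\operatorname{div}h-h(\nabla f,\cdot),\qquad Lh:=\Delta_fh+2\Rm(h)
$$
for symmetric $2$-tensors $h$, with the sign convention $\Rm(\bar g)=\Ric$. The spaces $L^2_f$, $H^1_f$ and the $L^2$-norm $\|\cdot\|_f$ refer to the measure $e^{-f}d\mu$. Following Cao, Hamilton and Ilmanen \cite{CHI}, we call $N$ \emph{linearly stable} if the quadratic form of $L$ on $N$ is non-positive on all $h\in H^1_f$ which satisfy $\divf h=0$ and are orthogonal to $\Ric$.

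Let $\UU=\UU(S)$ be the span of the $L^2_f$-eigentensors $\psi$ of $L$ with positive eigenvalue and $\divf\psi=0$. This space has finite dimension. As $L\Ric=\Ric$ and $\divf\Ric=0$, it contains $\Ric$ and $y_1\Ric,\dots,y_k\Ric$, with eigenvalues $1$ and $\frac12$. These tensors correspond to moving the singularity in time and along $\rel^k$. We therefore define the \emph{index}
\begin{equation}\label{index}
\ind(S):=\dim\UU-(k+1)\ \ge 0 .
\end{equation}

It has been expected since \cite{CHI} that unstable shrinkers disappear under generic perturbations. In dimension four this is part of the conjectural description of generic Ricci flow by Naff and Ozuch \cite{NO1} and Kim and Ozuch \cite[Section 1.1]{KO}. The latter authors also ask whether the initial metrics leading to an asymptotically conical shrinker of index $d$ form a submanifold of codimension $d$. The closest known results are the following.
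\begin{itemize}
\item[1)] Kr\"oncke \cite{Kr1} proved that a non-trivial ancient flow emerges from every compact shrinker which does not locally maximize Perelman's entropy. This concerns perturbations of the shrinker. It does not say whether they can be reached by perturbing the initial metric of a given singular flow.
\item[2)] Stolarski \cite{Sto} constructed closed Ricci flows with singularities modelled on any given asymptotically conical shrinker, stable or not.
\item[3)] Kim and Ozuch \cite{KO} proved that linearly stable asymptotically conical shrinkers arise from open sets of initial metrics. For the blowdown soliton, which is stable by \cite{NO1}, see also Shin \cite{Shin}.
\item[4)] For the mean curvature flow of hypersurfaces, unstable compact and conical singularities were removed by initial perturbations by Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS} and by Sun and Xue \cite{SX}. An important tool there is the one-sided perturbation, which has no evident analogue for the system \eqref{RF}.
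\end{itemize}

In Theorem \ref{main} we prove the expected statement for Type I singularities: \emph{the metrics which are modelled, at some point, on some shrinker $N\times\rel^k$ with linearly unstable $N$ form a meagre subset of $\Met(M)$. Moreover, a generic $d$-parameter family contains no metric modelled on a shrinker of index larger than $d$.} In this sense the index bounds the codimension from below. Among the excluded models are products of two positive Einstein manifolds \cite{CHI}, compact K\"ahler shrinkers with $h^{1,1}\ge2$ \cite{HM}, the Page and Chen--LeBrun--Weber metrics \cite{BO}, the shrinker of Bamler, Cifarelli, Conlon and Deruelle \cite{NO2}, and their products with $\rel^k$.

The full conjecture of \cite{KO} asks for more. Our set of good metrics is residual, and we do not show that it is open. We do not treat Type II singularities, nor points at which the blow-up limit fails to be unique. Neither do we exclude $\mathbb{CP}^2$, which is unstable only at third order \cite{Kr2}.

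The idea we start from is due to Jakob \cite[Theorems 3.1 and 3.2]{Jak}, who was motivated by Andrews \cite{And}. In DeTurck gauge the evolution operator is differentiable, and backward uniqueness for the adjoint equation forces its derivative to have dense range. Hence all unstable modes can be excited from time $0$ by a finite-dimensional family of perturbations. Three further arguments are needed at a singular time.
\begin{itemize}
\item[a)] By Baire's theorem, the blow-up limits of a generic Type I flow persist under all small perturbations.
\item[b)] A perturbation moves the singularity in an uncontrolled way. We record its time and its position along $\rel^k$ by $k+1$ numbers, the position by means of solutions of the heat equation. If $\ind(S)>0$, we have more than $k+1$ parameters. Then there are two perturbed flows whose records are much closer than their initial metrics.
\item[c)] The difference of these two flows grows from scale to scale, up to diffeomorphisms. So they cannot both stay near $S$, contrary to a).
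\end{itemize}
Several tools in b) and c) are adapted from other work. Comparing two flows by harmonic map heat flow is as in \cite{BK}, and gluing before fixing the gauge and removing unstable gauge modes are as in \cite{Sto,KO}. Polynomial weights are as in \cite{BrK}, and a radius adapted to the size of the error is used in \cite{BL}. The renormalization of almost linear functions by matrices follows \cite{CJN}. Growth arguments for nearby mean curvature flows appear in \cite{SX,Sz}.

The paper is organized in two further sections. Section \ref{prep} contains the dense range property and the analysis behind b) and c). Section \ref{mainsec} contains a) and the proof of the index bound.

\section{Preparation for the proofs of Theorems \ref{persist} and \ref{main}}\label{prep}

We write $|\xi|_l:=\sum_{i\le l}|\nabla^i\xi|$. On a pointed manifold $(M,g,x)$ we set $\rho:=1+d(x,\cdot)$. In this section we fix a shrinker $S=N\times\rel^k$, a point $o\in S$ and numbers $\Lambda\ge1$ and $f_0>\min f$. We shall also fix a small $\theta\in(0,\frac1{64}]$ depending only on these data. Constants $C$ depend only on these data and \emph{not} on $\theta$, whereas constants $C_\theta$ may depend on $\theta$ as well.

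By \cite{Chen,CaoZhou}, $S$ has polynomial volume growth, and for base points in the compact set $\{f\le f_0\}$
\begin{equation}\label{basic}
\Delta_ff=\tfrac n2-f,\quad |\nabla f|^2\le f,\quad C^{-1}\rho^2\le1+f\le C\rho^2,\quad \langle\nabla f,\nabla y\rangle=\tfrac12y .
\end{equation}

Let $g(t)$ and $\hat g(t)$ be Ricci flows, and let the diffeomorphisms $F_t:(M,\hat g(t))\to(M,g(t))$ evolve by harmonic map heat flow. Then $\tilde g=g+h:=(F_t)_*\hat g$ solves the Ricci--DeTurck equation with background $g(t)$, see \cite{Shi,Ham,BK}:
\begin{equation}\label{DT}
\partial_th=\tilde g^{ab}\nabla_a\nabla_bh+2\Rm(h)-\Ric\circ\, h-h\circ\Ric+\Rm*\,h*h+\nabla h*\nabla h .
\end{equation}
Here $*$ denotes contractions whose coefficients depend smoothly on $h$. The linearization at $h=0$ is the Lichnerowicz heat equation $\partial_tH=\Delta_LH$. If $\hat u$ solves the heat equation of $\hat g(t)$, the chain rule shows that $\tilde u:=\hat u\circ F_t^{-1}$ satisfies
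\begin{equation}\label{DTu}
\partial_t\tilde u=\tilde g^{ab}\nabla_a\nabla_b\tilde u .
\end{equation}
Both formulae are local.

The Ricci flow of $S$ is $\bar g(t)=|t|\Phi_t^*\bar g$, $t<0$, where $\Phi_t$ is generated by $|t|^{-1}\nabla f$ and $\Phi_{-1}=\mathrm{id}$. Note that $y\circ\Phi_t=|t|^{-1/2}y$. With $s=-\log|t|$, a tensor $|t|\Phi_t^*H(s)$ and a map $|t|^{1/2}W(s)\circ\Phi_t$ into $\rel^k$ solve the Lichnerowicz heat equation and the heat equation of $\bar g(t)$ if and only if
\begin{equation}\label{lin}
\partial_s(H,W)=\LL(H,W):=\big(LH,(\Delta_f+\tfrac12)W\big).
\end{equation}
Let $\VV$ be the span of the eigenvector fields of $\Delta_f+\frac12$ with positive eigenvalue. We write $\mathbf G(X):=(\Lie_X\bar g,dy(X))$, and $\Pi$ for the $L^2_f$-orthogonal projection onto $\UU$.

\begin{definition}\label{marked}
Let $(M,g,x)$ be a complete pointed $n$-manifold. We only consider $\delta\le\frac1{10}$ with $\{f\le f_0\}\subset B(o,\frac1{2\delta})$.
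\begin{itemize}
\item[a)] A \emph{$\delta$-chart} is an embedding $\iota$ of a neighbourhood of $\bar B:=\bar B(o,1/\delta)\subset S$ into $M$ such that $|\iota^*g-\bar g|_{\lfloor1/\delta\rfloor}<\delta$ on $\bar B$, and $x=\iota(p)$ for a point $p$ with $f(p)<f_0$ and $|y(p)|<\delta$.
\item[b)] Let $\varepsilon\ge\delta$. An \emph{$\varepsilon$-marking} for the $\delta$-chart $\iota$ is a smooth map $u:M\to\rel^k$ with
$$|u-y\circ\iota^{-1}|_3\le\varepsilon\rho^2\ \text{ on }\iota(\bar B),\qquad |u|_3\le\varepsilon\rho^2\ \text{ elsewhere}.$$
We then call $(M,g,x,\iota,u)$ an \emph{$\varepsilon$-marked manifold}.
\item[c)] A pointed Ricci flow $(M,g(t),x)$, $t\in[-2,0)$, on a closed connected $n$-manifold is \emph{admissible} if $|\Rm|\le\Lambda/|t|$ and $\operatorname{inj}\ge\sqrt{|t|}/\Lambda$. Its \emph{level} $i\in\mathbb N_0$ is $(M,g_i,x)$, where $g_i:=\theta^{-i}g(-\theta^i)$.
\item[d)] An \emph{$\varepsilon$-marked flow} is an admissible flow together with a solution $u:M\times[-1,0)\to\rel^k$ of its heat equation, charts $\iota_i$ and matrices $A_i\in GL(k)$, $A_0=I$, such that every $(M,g_i,x,\iota_i,u_i)$ with $u_i:=A_iu(-\theta^i)$ is an $\varepsilon$-marked manifold.
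\end{itemize}
\end{definition}

For $k=0$ the markings are void. On $\bar B$ the function $\rho\circ\iota$ is comparable with $1+d(p,\cdot)$, because a path from $x$ which leaves the chart has length at least $1/(4\delta)$. In particular every $\varepsilon$-marking satisfies
\begin{equation}\label{ugrowth}
|u|_3\le\varepsilon\rho^2+C\rho\quad\text{on }M.
\end{equation}
On an admissible flow, \eqref{DT} implies
\begin{equation}\label{subsol}
(\partial_t-\tilde g^{ab}\nabla_a\nabla_b)|h|^2\le2\kappa|t|^{-1}|h|^2
\end{equation}
with $\kappa=\kappa(n,\Lambda)>0$, wherever $|h|$ is smaller than a dimensional constant. By Lemma \ref{linear} below we can fix
$$K>\max\Big\{2\kappa+2,\ 4\sup_{|h|=1}|\Rm_{\bar g}(h)|\Big\}$$
such that $|\psi|_3+|X|_4=O(\rho^{K-1})$ for all $\psi\in\UU$ and $X\in\VV$. For pairs defined on a subset of a pointed manifold we put
$$
\|(h,w)\|:=\sup\,\max\{\rho^{-K}|h|_3,\ \rho^{-K-3}|w|_3\}.
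$$
We fix $C_*\ge1$ with $\|(\psi,0)\|\le C_*\|\psi\|_f$ for all $\psi\in\UU$ and all base points in $\{f\le f_0\}$. Finally let $\rho_0:=1+\operatorname{diam}\{f\le f_0\}$.

\begin{definition}\label{comp}
Let $(M,g,x,\iota,u)$ and $(M',g',x',\iota',u')$ be marked manifolds and $0<D<1$. An \emph{unstable comparison of size $D$} consists of a smooth embedding $\varphi:B(x,(\log D)^2)\to M'$ and a $k\times k$-matrix $J$, such that
\begin{equation}\label{hw}
h:=\varphi^*g'-g,\qquad w:=Ju'\circ\varphi-u
\end{equation}
satisfy
$$
\|(h,w)\|\le D,\qquad\|\Pi(\iota^*h)\|_f\ge\frac D{8C_*},\qquad d(\varphi(x),x')\le\rho_0 .
$$
Here $\iota^*h$ is set equal to zero outside $\bar B$ and wherever it is undefined.
\end{definition}

We can now state the three results of this section. The first is the counterpart for the Ricci flow of \cite[Theorems 3.1 and 3.2]{Jak}, and its ingredients are classical.

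\begin{theorem}\label{dense}
Let $g(t)$, $t\in[0,T)$, be a Ricci flow on a closed manifold, and let $0<t_1<t_2<T$.
\begin{itemize}
\item[1)] Let $\gamma_z$ be a smooth finite-dimensional family of metrics with $\gamma_{z_0}=g(0)$. For $z$ near $z_0$ the solution $\tilde g_z(t)$ of \eqref{DT} with $\tilde g_z(0)=\gamma_z$ exists on $[0,t_2]$ and depends smoothly on $(z,t)$. Its $z$-derivatives at $z_0$ solve $\partial_tH=\Delta_LH$. It is the push-forward of the Ricci flow of $\gamma_z$ by diffeomorphisms $F_{z,t}$ which depend smoothly on $(z,t)$, with $F_{z_0,t}=\mathrm{id}$.
\item[2)] The values $H(t_1)$ of the smooth solutions of $\partial_tH=\Delta_LH$ on $[0,T)$ are $C^3$-dense among all smooth symmetric $2$-tensors.
\end{itemize}
\end{theorem}

The vector $a$ in the next theorem records the position of the singularity along $\rel^k$.

\begin{theorem}\label{marking}
If $\theta$ is sufficiently small, there are $C_1\ge1$ and $\varepsilon_0>0$ such that the following holds for $\varepsilon\le\varepsilon_0$ and $\delta\le\delta_0(\varepsilon)$. Suppose that every level $i$ of an admissible flow has a $\delta$-chart $\iota_i$. Let $u$ solve the heat equation on $[-1,0)$, with $u(-1)$ an $\varepsilon$-marking for $\iota_0$. Then there is $a\in\rel^k$ with $|a|\le C_1\varepsilon$ such that $u-a$ and the charts $\iota_i$ define a $C_1\varepsilon$-marked flow.
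\end{theorem}

\begin{theorem}\label{growth}
If $\theta$ is sufficiently small, there are $\eta,\varepsilon_1>0$ and $C_\theta$ with the following properties.
\begin{itemize}
\item[1)] If the levels $i$ of two $\eta$-marked flows admit an unstable comparison of size $D\le\eta$, then their levels $i+1$ admit an unstable comparison of some size $D_+\in[2D,C_\theta D]$.
\item[2)] The levels $0$ of two $\varepsilon_1$-marked flows admit no unstable comparison of size $D\le\varepsilon_1$.
\end{itemize}
\end{theorem}

The proofs of Theorems \ref{marking} and \ref{growth} rest on three lemmas. The first is linear, and its part 1) is a variant of the growth estimates in \cite{CM}.

\begin{lemma}\label{linear}
Let $\mathcal A$ be $L$, or $\Delta_f+\frac12$ on functions or on vector fields. Let $c$ be the supremum of the norm of its term of order zero.
\begin{itemize}
\item[1)] The spectrum of $\mathcal A$ in $L^2_f$ is discrete and bounded above. An eigensection with eigenvalue $\lambda$ is $O((1+f)^\nu)$ for every $\nu>\max\{c-\lambda,0\}$, and its derivatives grow at most polynomially. On functions, the only non-negative eigenvalues are $\frac12$, for the constants, and $0$, for the components of $y$.
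\item[2)] Let $\mathcal A$ act on functions or $2$-tensors, let $\beta\in\rel$ and $\nu>\max\{c-\beta,0\}$, and let $P$ be the spectral projection for $(\beta,\infty)$. If $\xi$ is continuous and $|\xi|\le(1+f)^\nu$, then
$$|e^{s\mathcal A}(\xi-P\xi)|_3\le C(\beta,\nu)\,e^{\beta s}(1+f)^\nu\qquad\text{for }s\ge1 .$$
\item[3)] The span of the eigensections of $\LL$ with positive eigenvalue is the orthogonal sum of the invariant subspaces $\UU\times\{0\}$ and $\mathbf G(\VV)$.
\end{itemize}
\end{lemma}

\begin{proof}
1) Integrating the first identity in \eqref{basic} against $|\xi|^2e^{-f}$ gives $\|\sqrt f\xi\|_f\le C(\|\xi\|_f+\|\nabla\xi\|_f)$. So $H^1_f$ embeds compactly into $L^2_f$, and the spectrum is discrete. By \eqref{basic}, the function $\omega:=(1+f)^\nu$ satisfies
\begin{equation}\label{omega}
\Delta_f\omega=(-\nu+o(1))\,\omega\quad\text{at infinity}.
\end{equation}
Choose $\nu'\in(c-\lambda,\nu)$ and a compact set outside of which $\Delta_f\omega\le-\nu'\omega$. An eigensection $\psi$ satisfies $\Delta_f|\psi|\ge(\lambda-c)|\psi|$ weakly. For large $b$ the function $\zeta:=(|\psi|-b\omega)_+\in H^1_f$ vanishes near the compact set, and testing with it gives $\|\nabla\zeta\|_f^2\le(c-\lambda)\|\zeta\|_f^2$. Testing the inequality for $\omega$ with $\zeta^2/\omega$, after cutting off, gives $\|\nabla\zeta\|_f^2\ge\nu'\|\zeta\|^2_f$. Hence $\zeta=0$. Derivatives are bounded by elliptic estimates on balls of radius $1/\rho$. The last assertion follows from Bochner's formula: if $\Delta_f\phi=-\lambda'\phi$, then $\|\nabla^2\phi\|_f^2=(\lambda'-\frac12)\|\nabla\phi\|_f^2$.

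2) By 1), $|\xi-P\xi|\le C\omega$. Solving Dirichlet problems on an exhaustion, with the barrier $Ce^{Cs}\omega$, yields a solution $\xi(s)$ of $\partial_s\xi=\mathcal A\xi$ with initial value $\xi-P\xi$ and $|\xi(s)|\le Ce^{Cs}\omega$. By the energy identity, solutions of polynomial growth are given by the semigroup. Thus $\|\xi(s)\|_f\le Ce^{\beta s}$, and local estimates bound $e^{-\beta s}|\xi(s)|$ on each compact set, uniformly in $s\ge0$.

Outside a compact set we have $(\Delta_f+c)\omega\le\beta\omega$ by \eqref{omega}. The maximum principle therefore gives $|\xi(s)|\le Ce^{\beta s}\omega$; at infinity it is justified by adding a small multiple of $e^{Cs}(1+f)^{\nu+1}$ to the barrier. For the derivatives we return from \eqref{lin} to the equation on $\bar g(t)$, for an $s$-interval of length one, and use interior estimates. No weight is lost, because by \eqref{basic} the function $1+f$ changes by a bounded factor on unit balls and along the flow of $\nabla f$ in unit time.

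3) We use the identities, see \cite[Section 1]{CM},
$$L(\Lie_X\bar g)=\Lie_{(\Delta_f+1/2)X}\,\bar g,\qquad\divf Lh=(\Delta_f+\tfrac12)\divf h .$$
Together with 1) they show that $\divf$ and $X\mapsto-\frac12\Lie_X\bar g$ are mutually adjoint maps between the finite-dimensional $\lambda$-eigenspaces on tensors and on vector fields. So the first of these is the orthogonal sum of the kernel of $\divf$ and the image of the second. It remains to note that $\LL\mathbf G(X)=\mathbf G((\Delta_f+\frac12)X)$, since $dy$ is parallel, and that the fields $\partial_{y_i}\in\VV$ yield all pairs $(0,\text{const})$.
\end{proof}

\begin{lemma}\label{limits}
The following statements hold after passing to a subsequence.
\begin{itemize}
\item[1)] Let admissible flows $(M_j,g_j(t),x_j)$ have $\delta_j$-charts $\iota_j$ at level $0$ and $\delta_j^+$-charts $\iota_j^+$ at level $1$, where $\delta_j,\delta_j^+\to0$. Put $\hat\iota_j:=\iota_j\circ\Phi_{-\theta}^{-1}$. Then $\iota_j^*g_j(t)\to\bar g(t)$ locally smoothly on $S\times[-1,0)$. Moreover $(\iota^+_j)^{-1}\circ\hat\iota_j$ converges locally smoothly to an isometry $\Theta$ with $f\circ\Theta=f$ and $y\circ\Theta=Uy$, where $U$ is orthogonal.
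\item[2)] Consider pairs of $\varepsilon_j$-marked manifolds with $\varepsilon_j\to0$, matrices $J_j$, and embeddings $\varphi_j:B(x_j,R_j)\to M'_j$ with $R_j\to\infty$ and $d(\varphi_j(x_j),x_j')$ bounded. Suppose that the differences \eqref{hw} tend to $0$ in $C^3$ on balls of every fixed radius. Then $J_j$ converges, and $\Theta_j:=(\iota'_j)^{-1}\circ\varphi_j\circ\iota_j$ is bounded in $C^4_{loc}$ and converges in $C^3_{loc}$ to an isometry preserving $f$. Moreover $d(\varphi_j(x_j),x'_j)\le\rho_0$ for large $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Theta_j$ be embeddings of exhausting domains of $S$ into $S$, with $\Theta_j(o)$ bounded and $\Theta_j^*\bar g\to\bar g$ in $C^l_{loc}$, $l\ge3$. The transformation rule for Christoffel symbols bounds $\Theta_j$ in $C^{l+1}_{loc}$. Any limit $\Theta$ is an injective local isometry, hence an isometry by completeness. The functions $y\circ\Theta$ and $f\circ\Theta-f$ have vanishing Hessians, so they are affine in $y$. If $\Theta$ maps a zero of $y$ to a zero of $y$, then $y\circ\Theta=Uy$ with $U$ orthogonal. In this case $f\circ\Theta-f$ is constant by the last identity in \eqref{basic}, and zero by \eqref{soliton}.

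1) By Shi's estimates \cite{Shi}, $\iota_j^*g_j(t)$ subconverges to a complete Ricci flow starting at $\bar g$, with bounded curvature on compact time intervals. Such flows are unique by Chen and Zhu \cite{ChenZhu}, so the limit is $\bar g(t)$. Let $p$ and $p^+$ be the limits of the base points in the two charts. Then $\Theta$ maps the zero $\Phi_{-\theta}(p)$ of $y$ to the zero $p^+$ of $y$, and the preceding paragraph applies.

2) We obtain an isometry $\Theta$, and $J_j(y\circ\Theta+o(1))\to y$ locally uniformly. The components of $y\circ\Theta$ are linearly independent, so $J_j$ converges to an invertible $J$ with $Jy\circ\Theta=y$. Hence $\Theta$ preserves the zeros of $y$, and therefore $f$. Thus $d(\varphi_j(x_j),x'_j)$ tends to the distance between two points of $\{f\le f_0\}$, which is at most $\rho_0-1$.
\end{proof}

\begin{lemma}\label{gauge}
Consider pairs of admissible flows $g_j(t)$, $g'_j(t)$ and embeddings $\varphi_j:B(x_j,R_j)\to M'_j$ with $R_j\to\infty$ and $\sup|\varphi_j^*g'_j(-1)-g_j(-1)|_3\to0$. Balls refer to the time $-1$. For large $j$ there are embeddings $\varphi_{j,t}:\bar B(x_j,R_j/3)\to M'_j$, $t\in[-1,-\theta]$, which start at $\varphi_j$ and stay within distance $o(1)$ of it, such that:
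\begin{itemize}
\item[1)] $h_j:=\varphi_{j,t}^*g'_j-g_j$ solves \eqref{DT}, and $u'\circ\varphi_{j,t}$ solves \eqref{DTu} for every solution $u'$ of the heat equation of $g'_j(t)$;
\item[2)] $h_j$ and $\nabla h_j$ tend to $0$ uniformly in the parabolic H\"older norm $C^{\alpha,\alpha/2}$, $\alpha=\frac12$.
\end{itemize}
\end{lemma}

\begin{proof}
All these flows have uniformly bounded geometry on $[-1,-\theta]$, and the maps $\varphi_j$ are uniformly bounded in $C^4$ on $B(x_j,R_j-1)$. So $e_j:=\varphi_j^*g_j'(t)-g_j(t)$ and $\partial_te_j$ are bounded there in $C^3$.

We claim that $e_j\to0$ in $C^2$, uniformly on $B(x_j,R_j/2)\times[-1,-\theta]$. Given points $z_j\in B(x_j,R_j/2)$, take pointed limits of the two flows at $z_j$ and at $\varphi_j(z_j)$. The maps $\varphi_j$ subconverge to a local isometry between the limits at time $-1$. The pull-back of the second limit flow is complete, has bounded curvature and has the same initial metric as the first. By \cite{ChenZhu} the two coincide, which proves the claim.

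Take cut-off functions $\chi_j$ with uniformly bounded derivatives, supported in $B(x_j,R_j/2)$ and equal to $1$ on $B(x_j,2R_j/5)$. Put $\hat g_j:=g_j+\chi_je_j$. We look for a harmonic map heat flow $F_t:(M_j,\hat g_j(t))\to(M_j,g_j(t))$ of the form $F_t=\exp^{g_j(-1)}V_t$ with $V_{-1}=0$. This is a semilinear parabolic system for $V$ on a closed manifold, whose Schauder constants do not depend on $j$. Its inhomogeneity is the tension field of the identity, which tends to $0$ in $C^{\alpha,\alpha/2}$. The contraction principle therefore yields smooth solutions on $[-1,-\theta]$ with $V\to0$ in $C^{2+\alpha,1+\alpha/2}$. For large $j$ the $F_t$ are diffeomorphisms. As $\hat g_j=\varphi_j^*g'_j$ on $B(x_j,2R_j/5)$, the maps $\varphi_{j,t}:=\varphi_j\circ F_t^{-1}$ have the asserted properties.
\end{proof}

We also record the barriers to be used below. On an admissible flow let $\rho$ and $\rho_+$ be the weights of the levels $0$ and $1$. Smoothing $\rho$ gives a function $r$ with $\rho\le r\le\rho+C$ and $|\nabla r|+|\nabla^2r|\le C_\theta$ for all $t\in[-1,-\theta]$. Put $\sigma:=r+\Gamma(1+t)$. If $\Gamma\ge C_\theta$ and $\frac12g\le\tilde g\le2g$, then
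\begin{equation}\label{barrier}
(\partial_t-\tilde g^{ab}\nabla_a\nabla_b)\sigma^l\ge\tfrac12\Gamma\sigma^{l-1}\quad(1\le l\le2K+3),\qquad(\partial_t-\tilde g^{ab}\nabla_a\nabla_b)e^\sigma\ge0 .
\end{equation}
Hamilton's distance estimate \cite[Theorem 17.2]{Ham} reads here $\partial_td_t\ge-C|t|^{-1/2}$. It implies
\begin{equation}\label{distort}
\rho\le\sqrt\theta\,\rho_++C .
\end{equation}
Consequently, if $\rho_+(z)$ is large in terms of $\theta$ and $\Gamma$, then
\begin{equation}\label{far}
\sigma\le2\sqrt\theta\,\rho_+(z)\quad\text{on } B_{g(-\theta)}(z,\sqrt\theta)\times[-2\theta,-\theta].
\end{equation}
After rescaling by $\theta^{-1}$, interior estimates on these cylinders hold with constants independent of $\theta$.

\bigskip\noindent
\underline{Proof of Theorem \ref{dense}}:

1) The map which sends $h$ to its initial value and to its defect in equation \eqref{DT} is smooth near $h=0$, between parabolic H\"older spaces of any order on $M\times[0,t_2]$. Its derivative at $0$ is $H\mapsto(H(0),\partial_tH-\Delta_LH)$, which is an isomorphism by Schauder theory. The inverse function theorem gives $\tilde g_z$. The diffeomorphisms are obtained by integrating the DeTurck vector field, which vanishes for $z=z_0$.

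2) Let $0<t'\le t_1$, and let $\xi_0\in L^2$ be orthogonal to all values $H(t')$. Solve the adjoint equation backwards from $\xi_0$. In the variable $s=t'-t$ it has the form $\partial_s\xi=\Delta\xi+\Rm*\,\xi$, and $\xi$ is smooth for $s>0$. The $L^2$-pairing of $\xi$ with any solution $H$ is constant in time, so $\xi=0$ at $s=t'$.

We now use backward uniqueness in the sense of Lions and Malgrange \cite{LM}. The quantities $E:=\int|\xi|^2$ and $I:=\int|\nabla\xi|^2$ satisfy
$$E'=-2I+O(E),\qquad I'=-2\int|\Delta\xi|^2+O(E+I),\qquad I^2\le E\int|\Delta\xi|^2 .$$
Thus $(I/E)'\le\mathrm{const}\,(1+I/E)$ as long as $E>0$. If $E(s_1)>0$ for some $s_1>0$, then $(\log E)'$ stays bounded below after $s_1$, which contradicts $E(t')=0$. Hence $\xi_0=0$, and the values $H(t')$ are dense in $L^2$.

Finally let $\zeta$ be smooth. If $t'<t_1$ is close to $t_1$, the solution with value $\zeta$ at time $t'$ is $C^3$-close to $\zeta$ at time $t_1$. The solution operator from $t'$ to $t_1$ is bounded from $L^2$ to $C^3$. So it suffices to approximate $\zeta$ in $L^2$ by values $H(t')$. \qed

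\bigskip\noindent
\underline{Proof of Theorem \ref{marking}}:

We first claim that there are $A\in GL(k)$ and $b\in\rel^k$, with $|A^{-1}|\le2$ and $|b|\le C\varepsilon$, such that
$$u_+:=\theta^{-1/2}A\,(u(-\theta)-b)$$
is an $\varepsilon$-marking of level $1$ for $\iota_1$. Suppose that this fails for a fixed $\varepsilon$ along a sequence with $\delta\to0$, and apply Lemma \ref{limits}, 1). By \eqref{ugrowth}, \eqref{barrier} and the maximum principle,
\begin{equation}\label{ubar}
|u|\le\varepsilon\sigma^2+C\sigma\quad\text{on }M\times[-1,-\theta].
\end{equation}
By Schauder estimates, $u\circ\iota_0$ subconverges to a solution of the heat equation of $\bar g(t)$ of quadratic growth. Its initial value is $y+\xi$ with $|\xi|\le\varepsilon\rho^2$.

Choose $\mu\in(0,\frac12)$ such that $\Delta_f+\frac12$ has no eigenvalue in $[-\mu,0)$ on functions. We use \eqref{lin} and Lemma \ref{linear} with $\nu=1$, $\beta=-\mu$ and $s=|\log\theta|$. It follows that $\theta^{-1/2}u(-\theta)\circ\hat\iota$ converges locally smoothly to
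$$\theta^{-1/2}b+(I+E)y+\zeta,\qquad|b|+|E|\le C\varepsilon,\qquad|\zeta|_3\le C\varepsilon\theta^\mu\rho_+^2 ,$$
with a vector $b$ and a matrix $E$. Put $A:=U(I+E)^{-1}$, so that $|A|,|A^{-1}|\le2$ if $\varepsilon_0$ is small. Then $(u_+-y\circ\iota_1^{-1})\circ\hat\iota\to A\zeta$, and $|A\zeta|_3\le\frac12\varepsilon\rho_+^2$ if $\theta$ is small. So for every fixed $R_1$ the required inequality eventually holds on $\{\rho_+\le R_1\}$.

On $\{\rho_+\ge R_1\}$, estimates \eqref{far}, \eqref{ubar} and interior estimates give
$$|u_+|_3\le C\sqrt\theta\,\varepsilon\rho_+^2+C_\theta\rho_+ ,$$
and $|y\circ\iota_1^{-1}|_3\le C\rho_+$ holds in the chart. If $C\sqrt\theta\le\frac12$ and $R_1=R_1(\theta,\varepsilon)$ is large, the required inequalities hold here as well. This contradiction proves the claim.

We apply the claim successively to the admissible flows $\theta^{-i}g(\theta^it)$. This gives solutions
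$$u^{(0)}:=u,\qquad u^{(i+1)}:=\theta^{-1/2}A^{(i)}(u^{(i)}-b_i)$$
of the heat equation such that $u^{(i)}(-\theta^i)$ is an $\varepsilon$-marking of level $i$. Since $\sqrt\theta\,|(A^{(i)})^{-1}|\le\frac12$, a geometric series solves the equations $a_i=b_i+\sqrt\theta\,(A^{(i)})^{-1}a_{i+1}$ with $|a_i|\le C\varepsilon$. Then
$$u^{(i+1)}-a_{i+1}=\theta^{-1/2}A^{(i)}(u^{(i)}-a_i).$$
So each $u^{(i)}-a_i$ is an invertible linear image of $u-a_0$. Its value at time $-\theta^i$ is a $C_1\varepsilon$-marking, because $\rho\ge1$. We take $a:=a_0$. \qed

\bigskip\noindent
\underline{Proof of Theorem \ref{growth}}:

1) After rescaling we may assume $i=0$. Consider a sequence of pairs of $\eta$-marked flows with $\eta\to0$, and unstable comparisons $(\varphi,J)$ of sizes $D\le\eta$. We suppress the sequence index. It suffices to construct the new comparisons along a subsequence, with $C_\theta$ independent of the sequence.

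Put $R:=(\log D)^2$. Then $\sup|h|_3\le D(1+R)^K\to0$, whereas $e^{-R/20}$ tends to zero faster than every power of $D$. By Lemma \ref{limits}, 2) we may assume that $J$ is bounded. Lemma \ref{gauge} provides $\varphi_t$ and $h(t)$. The map $w(t):=Ju'(t)\circ\varphi_t-u(t)$ satisfies
\begin{equation}\label{weq}
\partial_tw=\tilde g^{ab}\nabla_a\nabla_bw+(\tilde g^{ab}-g^{ab})\nabla_a\nabla_bu .
\end{equation}

$\alpha$) \emph{Pointwise bounds.} By \eqref{ugrowth}, \eqref{ubar} and Schauder estimates we have $|u|_2\le C_\theta\rho^2$ on $[-1,-\theta]$ and $|u|_5\le C_\theta\rho^2$ on $[-2\theta,-\theta]$. The same holds for $u'$. In particular $|w|\le C_\theta R^2$.

By \eqref{subsol} and \eqref{barrier}, the function $|t|^{-2\kappa}(D^2\sigma^{2K}+e^{\sigma-R/3})$ is an upper barrier for $|h|^2$ on $\bar B(x,R/3)$; on the lateral boundary we only use $|h|\le1$. Hence eventually
\begin{equation}\label{hb}
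|h|\le2\theta^{-\kappa}D\sigma^K\quad\text{on }\bar B(x,R/4)\times[-1,-\theta].
\end{equation}
The last term in \eqref{weq} is therefore at most $C_\theta D\sigma^{K+2}$. We enlarge $\Gamma$ so that $\Gamma/2$ exceeds this constant, which preserves both bounds. Then $D\sigma^{K+3}+C_\theta R^2e^{\sigma-R/4}$ is an upper barrier on $\bar B(x,R/4)$ for $\langle e,w\rangle$, for every unit vector $e$. Thus eventually
\begin{equation}\label{wb}
|w|\le2D\sigma^{K+3}\quad\text{on }\bar B(x,R/5)\times[-1,-\theta].
\end{equation}

$\beta$) \emph{Decay far from the base point.} Put $\tilde h:=\theta^{-1}h(-\theta)$ and $\tilde w:=\theta^{-1/2}w(-\theta)$, and measure both with the metric $g_1$ of level $1$. By Lemma \ref{gauge}, 2) we can read \eqref{DT} and \eqref{weq} as linear equations whose coefficients tend to those of $\partial_t-\Delta_L$ and $\partial_t-\Delta$. This convergence is uniform in $C^{\alpha,\alpha/2}$, and by bootstrapping it is uniformly smooth on $B(x,R/5)\times[-2\theta,-\theta]$. Interior estimates together with \eqref{far}, \eqref{hb} and \eqref{wb} give
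$$
|\tilde h|_3\le C\theta^{K/2-\kappa}D\rho_+^K,\qquad|\tilde w|_3\le C\theta^{K/2+1}D\rho_+^{K+3}+C_\theta D\rho_+^{K+2}
$$
on $B(x,R/6)\cap\{\rho_+\ge R_1\}$. Recall that $K>2\kappa+2$. For small $\theta$ and large $R_1=R_1(\theta)$ we conclude that
\begin{equation}\label{outer}
\|(\tilde h,\tilde w)\|\le D\quad\text{on }B(x,R/6)\cap\{\rho_+\ge R_1\},
\end{equation}
where the norm is now taken with the weight $\rho_+$.

$\gamma$) \emph{The linear limit.} We apply Lemma \ref{limits}, 1). By uniqueness for the heat equation under polynomial growth, $u(t)\circ\iota_0\to y$, and so $\nabla^2u\to0$ locally. Write the markings of level $1$ as $u_1=\theta^{-1/2}Au(-\theta)$ and $u_1'=\theta^{-1/2}A'u'(-\theta)$. Then $A^{-1}u_1\circ\hat\iota\to y$ locally smoothly, while $u_1\circ\hat\iota\to Uy$. Hence $A\to U$.

By \eqref{hb}, \eqref{wb} and Schauder estimates up to $t=-1$, the pairs $\iota_0^*(h,w)/D$ subconverge to a solution of the linearized equations on $\bar g(t)$, of polynomial growth. Its initial value $(H,W)$ satisfies $|H|\le\rho^K$ and $|W|\le\rho^{K+3}$. By dominated convergence, $\|\Pi H\|_f\ge1/(8C_*)$. Let $s:=|\log\theta|$. From \eqref{lin} and Lemma \ref{linear} with $\beta=0$ we obtain, locally smoothly,
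$$
\hat\iota^{\,*}(\tilde h,\tilde w)/D\ \longrightarrow\ e^{s\LL}(H,W)=(\psi,0)+\mathbf G(X)+\zeta .
$$
Here $\psi=e^{sL}\Pi H\in\UU$ and $X\in\VV$. The remainder $\zeta$ is orthogonal to $\UU\times\{0\}$, and $\|\zeta\|\le C_2$ with $C_2$ independent of $\theta$. We have used that the new base point lies in $\{f\le f_0\}$, since $\Theta$ preserves $f$.

If $\lambda_0$ is the least positive eigenvalue of $L$, then $\theta^{-\lambda_0}/(8C_*)\le\|\psi\|_f\le C_\theta$. We take $\theta$ so small that this implies
\begin{equation}\label{thetachoice}
C_*\|\psi\|_f\ge C_2+2 .
\end{equation}

$\delta$) \emph{Change of gauge.} By the choice of $K$ there is a compactly supported function $\chi$ on $S$ with $\|\mathbf G((1-\chi)X)\|\le1$. Let $\Psi$ be the flow of $\hat\iota_*(\chi X)$ at time $-D$. We define
$$
D_+:=2C_*\|\psi\|_fD,\qquad\varphi_+:=\varphi_{-\theta}\circ\Psi,\qquad J_+:=AJ(A')^{-1}.
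$$
Then $2D\le D_+\le C_\theta D$. By \eqref{distort} and $\sqrt\theta\le\frac18$, the $g_1$-ball of radius $(\log D_+)^2$ about $x$ eventually lies in $B(x,R/6)$, and we restrict $\varphi_+$ to it. The new differences are
$$h_+=\Psi^*(g_1+\tilde h)-g_1,\qquad w_+=(u_1+A\tilde w)\circ\Psi-u_1 .$$
Outside a fixed compact set, $(h_+,A^{-1}w_+)$ equals $(\tilde h,\tilde w)$. Locally smoothly we have
$$\hat\iota^{\,*}(h_+,A^{-1}w_+)/D\ \longrightarrow\ (\psi,0)+\mathbf G((1-\chi)X)+\zeta .$$
As $A$ tends to an orthogonal matrix, \eqref{outer} and \eqref{thetachoice} give
$$\limsup\|(h_+,w_+)\|/D\le C_*\|\psi\|_f+1+C_2<2C_*\|\psi\|_f .$$
So eventually $\|(h_+,w_+)\|\le D_+$. Lie derivatives along fields of polynomial growth are orthogonal to $\UU$, and $\Theta$ preserves $\UU$ and $\|\cdot\|_f$. Dominated convergence thus shows that $\|\Pi(\iota_1^*h_+)\|_f/D_+\to1/(2C_*)$. Finally, the $g_1'$-distance from $\varphi_+(x)$ to $x'$ is bounded. By Lemma \ref{limits}, 2) it is at most $\rho_0$ along a subsequence. Hence $(\varphi_+,J_+)$ is an unstable comparison of size $D_+$.

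\medskip
2) Suppose that there are counterexamples for a sequence of values $\varepsilon_j\to0$. Iterating part 1), we reach levels which admit unstable comparisons $(\varphi_j,J_j)$ of sizes $D_j\in[\sqrt{\varepsilon_j},C_\theta\sqrt{\varepsilon_j}]$. Let $\iota_j$ be the charts of the first flows at these levels, and let $\Theta_j$ be as in Lemma \ref{limits}, 2). The errors of the charts and markings are locally $O(\varepsilon_j)=o(D_j)$. So along a subsequence
\begin{equation}\label{expand}
(\Theta_j^*\bar g-\bar g)/D_j\to H:=\lim\iota_j^*h_j/D_j,\qquad J_j\,y\circ\Theta_j=y+O(D_j)\qquad\text{in }C^2_{loc}.
\end{equation}
Here $|H|_2\le\rho^K$ and $\Pi H\ne0$.

The metric $\Theta_j^*\bar g$ solves the soliton equation with the potential $f\circ\Theta_j=:f+\ell_j$, and $\ell_j\to0$ in $C^3_{loc}$. Subtracting \eqref{soliton} gives $\nabla^2\ell_j=O(D_j)$ locally. Pulling back the last identity in \eqref{basic} by $\Theta_j$, multiplying it by $J_j$ and using \eqref{expand}, we also get $\langle\nabla\ell_j,\nabla y\rangle=O(D_j)$ locally.

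It follows that $|\nabla\ell_j(o)|=O(D_j)$. Otherwise a subsequence of $(\ell_j-\ell_j(o))/|\nabla\ell_j(o)|$ would converge to a non-constant function with vanishing Hessian and with gradient orthogonal to $\nabla y$, and no such function exists. Hence $(\ell_j-\ell_j(o))/D_j$ subconverges to a function $\ell$, first in $C^1_{loc}$ and then, by the soliton equation, in $C^2_{loc}$. In the limit we obtain the linearized soliton equation, compare \cite{CHI,CM}:
$$
LH=\Lie_Y\bar g,\qquad Y:=\divf H-\tfrac12\nabla\operatorname{tr}H+\nabla\ell .
$$
It shows that $\nabla^2\ell$ grows at most polynomially, and hence so do $Y$ and $\nabla Y$. For $\psi\in\UU$ with $L\psi=\lambda\psi$ we may therefore integrate by parts:
$$\lambda\langle H,\psi\rangle_f=\langle LH,\psi\rangle_f=-2\langle Y,\divf\psi\rangle_f=0 .$$
Since $\lambda>0$, this gives $\Pi H=0$, a contradiction. \qed

\section{Main theorems \ref{persist} and \ref{main} and their proofs}\label{mainsec}

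Let $M$ be closed and connected, $d\ge0$ and $Q:=[0,1]^d$. The space $\mathcal F_d:=C^\infty(Q,\Met(M))$ of $d$-parameter families is an open subset of a Fr\'echet space. Its residual subsets are therefore dense. Note that $\mathcal F_0=\Met(M)$. We put
$$\TT_\Lambda:=\{g\in\Met(M)\,:\,T(g)\le\Lambda,\ (T(g)-t)|\Rm_{g(t)}|\le\Lambda\text{ on }M\times[0,T(g))\}.$$
Let $\mathcal M_*$ be the set of isometry classes of complete connected pointed $n$-manifolds. By \cite{ABC}, smooth pointed convergence is induced by a separable metrizable topology on $\mathcal M_*$.

\begin{theorem}\label{persist}
\begin{itemize}
\item[1)] Each set $\TT_\Lambda$ is closed, and $T$ is continuous on it.
\item[2)] There is a residual set $\RR_d\subset\mathcal F_d$ with the following property. Let $G\in\RR_d$, $(q,x)\in Q\times M$ and $\Lambda\in\mathbb N$ with $G(q)\in\TT_\Lambda$. Let $\mathcal O\subset\mathcal M_*$ be an open set containing $\Omega(G(q),x)$. Then there is $l\in\mathbb N$, and for every $G'$ near $G$ there is $(q',x')\in Q\times M$, such that $g':=G'(q')$ satisfies
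\begin{equation}\label{pers}
g'\in\TT_\Lambda,\qquad(M,(g')^\tau,x')\in\mathcal O\quad\text{for all }0<\tau\le T(g')/l .
\end{equation}
Moreover $(q',x')=(q,x)$ for $G'=G$, and $(q',x')\to(q,x)$ as $G'\to G$.
\end{itemize}
\end{theorem}

\begin{proof}
1) Let $g_j\in\TT_\Lambda$ converge to $g$, and assume $T(g_j)\to T_\infty$. By continuous dependence on the initial metric, $T(g)\le T_\infty$ and the flows converge smoothly on compact subintervals of $[0,T(g))$. Hence $|\Rm_{g(t)}|\le\Lambda/(T_\infty-t)$. As the curvature blows up at $T(g)$, we get $T_\infty=T(g)$ and $g\in\TT_\Lambda$.

2) Fix a countable family of closed balls $\mathcal B\subset Q\times M$ which contains a neighbourhood basis of each point. Fix also a metric on $\mathcal M_*$, and let $\mathcal K$ run through the finite unions of closed balls with rational radii and centres in a countable dense set. For $\Lambda,l\in\mathbb N$ let $\mathcal C(\Lambda,l,\mathcal K,\mathcal B)$ be the set of families $G'$ for which some $(q',x')\in\mathcal B$ satisfies \eqref{pers} with $\mathcal K$ in place of $\mathcal O$. This set is closed, by 1), continuous dependence and the compactness of $\mathcal B$. So its boundary is nowhere dense. We define $\RR_d$ as the complement of the union of these countably many boundaries.

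Now let $G,q,x,\Lambda,\mathcal O$ be as in the statement, and put $g:=G(q)$. By Shi's estimates and Perelman's non-collapsing theorem \cite{Per}, the pointed manifolds $(M,g^\tau,x)$ with $\tau\le T(g)/2$ form a relatively compact subset of $\mathcal M_*$. Thus $\Omega(g,x)$ is compact, and it lies in the interior of some $\mathcal K\subset\mathcal O$. Moreover there is $l$ with $(M,g^\tau,x)\in\mathcal K$ for $\tau\le T(g)/l$.

Take balls $\mathcal B_i\ni(q,x)$ shrinking to $(q,x)$. Then $G$ lies in each $\mathcal C(\Lambda,l,\mathcal K,\mathcal B_i)$, and hence in its interior. So these sets contain decreasing neighbourhoods $\mathcal N_i$ of $G$ with $\bigcap_i\mathcal N_i=\{G\}$. For $G'\in\mathcal N_i\setminus\mathcal N_{i+1}$ we choose $(q',x')$ in $\mathcal B_i$.
\end{proof}

Together with the three theorems of Section \ref{prep} this yields our main result. Note that the set $\RR_d$ does not depend on the shrinker.

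\begin{theorem}\label{main}
Let $M$ be a closed connected manifold of any dimension, and let $\RR_d\subset\mathcal F_d$ be the residual sets from Theorem \ref{persist}.
\begin{itemize}
\item[1)] If $G\in\RR_d$ and some metric $G(q)$ is modelled on a shrinker $S$ at some point, then $\ind(S)\le d$.
\item[2)] If $g\in\RR_0$ is modelled on $N\times\rel^k$ at some point, where $N$ has no Euclidean factor, then $N$ is linearly stable.
\item[3)] Let $g\in\RR_0$ with $T(g)<\infty$. Suppose that $(M,c_jg(t_j))$ converges smoothly, modulo diffeomorphisms, to a closed Riemannian manifold, for some $t_j\nearrow T(g)$ and $c_j\nearrow\infty$. Then the limit is homothetic to a linearly stable shrinker.
\end{itemize}
\end{theorem}

\begin{proof}
1) Let $g:=G(q)$ be modelled on $S=N\times\rel^k$ at $x$, and put $T:=T(g)$. We assume
\begin{equation}\label{toomany}
m:=\dim\UU>d+1+k
\end{equation}
and derive a contradiction.

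$\alpha$) \emph{The constants.} After a translation along $\rel^k$, every element of $\Omega(g,x)$ has the form $(S,p)$ with $y(p)=0$. We claim that $f(p)$ is bounded for these points. Suppose that $f(p_j)\to\infty$. By \eqref{soliton} and \eqref{basic}, $|\nabla f|(p_j)\to\infty$, the Hessian of $f$ is bounded, and $\nabla f\perp\nabla y$ at $p_j$. As $\Omega(g,x)$ is compact, $(S,p_j)$ subconverges to a manifold isometric to $S$. On it, $y$ and $(f-f(p_j))/|\nabla f|(p_j)$ subconverge to $k+1$ functions with parallel orthonormal gradients. This contradicts the maximality of $k$. So we can fix $f_0$ larger than all these values $f(p)$.

Let $g\in\TT_{\Lambda_0}$ with $\Lambda_0\in\mathbb N$. Perelman's non-collapsing constant is uniform for initial metrics near $g$ and for times up to $\Lambda_0$. Hence there is $\Lambda$ such that the flows $\tau^{-1}g'(T(g')+\tau t)$ are admissible, for all $g'\in\TT_{\Lambda_0}$ near $g$ and all $\tau\le T(g')/2$. We apply Section \ref{prep} to $S$, $\Lambda$ and $f_0$. Fix $\theta$ as required in Theorems \ref{marking} and \ref{growth}, and then $\varepsilon\le\varepsilon_0$ with $C_1\varepsilon\le\varepsilon_1$.

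For small $\delta$ let $\chi$ be a cut-off function on $S$ with $|\chi|_3\le C$, supported in $B(o,1/\delta)$ and equal to $1$ on $B(o,\frac1{2\delta})$. Recall that $|y|_3\le C\rho$ and that $|\psi|_3=O(\rho^{K-1})$ for $\psi\in\UU$. So we can fix $\delta\le\delta_0(\varepsilon)$ such that for every $\delta$-chart $\iota$ the map $\iota_*(\chi y)$, extended by zero, is an $\varepsilon/2$-marking, and
\begin{equation}\label{transplant}
\|(\iota_*(\chi\psi),0)\|\le\tfrac32C_*\|\psi\|_f,\qquad\|\Pi(\chi\psi)\|_f\ge\tfrac34\|\psi\|_f\qquad\text{for }\psi\in\UU .
\end{equation}
The set $\mathcal O\subset\mathcal M_*$ of pointed manifolds which have a $\delta$-chart is open and contains $\Omega(g,x)$. Let $l$ be given by Theorem \ref{persist} for $\Lambda_0$ and $\mathcal O$. Put $\tau:=T/(3l)$ and $t_1:=T-\tau$, and fix a $\delta$-chart $\iota$ of $(M,g^\tau,x)$.

$\beta$) \emph{The perturbations.} Let $\psi_1,\dots,\psi_m$ be an orthonormal basis of $\UU$. By Theorem \ref{dense}, 2) there are solutions $H_1,\dots,H_m$ of $\partial_tH=\Delta_LH$ along $g(t)$ such that $\tau^{-1}H_i(t_1)$ is as close to $\iota_*(\chi\psi_i)$ in $C^3$ as we wish. By \eqref{transplant} we can arrange that for every unit vector $e\in\rel^m$ the tensor $h_e:=\tau^{-1}\sum_ie_iH_i(t_1)$ on $(M,g^\tau,x)$ satisfies
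\begin{equation}\label{he}
\|(h_e,0)\|\le2C_*,\qquad\|\Pi(\iota^*h_e)\|_f\ge\tfrac12 .
\end{equation}
For small $v\in\rel^m$ consider the family $G_v:=G+\sum_iv_iH_i(0)$. Let $(q_v,x_v)$ be the point assigned to it by Theorem \ref{persist}. Let $g_v(t)$ be the Ricci flow of $G_v(q_v)$, and $T_v$ its singular time. Then $(q_v,x_v,T_v)\to(q,x,T)$ as $v\to0$. We need no other regularity in $v$.

Fix $t_2\in(t_1,T)$. Let $\tilde g(q',v,t)$, $t\le t_2$, be the Ricci--DeTurck flow of $G_v(q')$ with background $g(t)$, given by Theorem \ref{dense}, 1). Let $F_v$ be the corresponding diffeomorphism for the parameter $(q_v,v)$ and the time $T_v-\tau$. For small $v$ the flows
$$\gamma_v(t):=\tau^{-1}(F_v)_*\,g_v(T_v+\tau t),\qquad t\in[-2,0),$$
with base points $F_v(x_v)$ are admissible. By \eqref{pers}, all their levels have $\delta$-charts. As $v\to0$, the base points tend to $x$, and
\begin{equation}\label{level0}
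\gamma_v(-1)=\tau^{-1}\tilde g(q_v,v,T_v-\tau)
\end{equation}
tends smoothly to $g^\tau$. So for small $v$ the fixed map $\iota$ is a $\delta$-chart of level $0$, and the fixed map $u_0:=\iota_*(\chi y)$ is an $\varepsilon$-marking for it. Theorem \ref{marking} gives $a_v\in\rel^k$ with $|a_v|\le\varepsilon_1$ such that $\gamma_v$ becomes an $\varepsilon_1$-marked flow, with chart $\iota$ and marking $u_0-a_v$ at level $0$.

$\gamma$) \emph{Counting dimensions.} The map $Z(v):=(q_v,T_v,a_v)$ is bounded and takes values in $\rel^{m'}$, where $m':=d+1+k<m$ by \eqref{toomany}. A small cube $[0,r]^m$ contains $P^m$ points with mutual distances at least $r/P$, for every $P\in\mathbb N$. By the pigeonhole principle, two of them have images at distance at most $\mathrm{const}\cdot P^{-m/m'}$, and this is $o(r/P)$ as $P\to\infty$. Hence there are $v_j\ne v_j'$, both tending to $0$, with
\begin{equation}\label{pigeon}
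|Z(v_j')-Z(v_j)|=o(|v'_j-v_j|).
\end{equation}
We may assume that $(v_j'-v_j)/|v'_j-v_j|$ converges to a unit vector $e$.

We compare the levels $0$ of $\gamma_{v_j}$ and $\gamma_{v'_j}$ by means of $\varphi=\mathrm{id}$ and $J=I$. The map $\tilde g$ is smooth, and its derivative with respect to the $i$-th component of $v$ at $(q,0,t_1)$ is $H_i(t_1)$. So \eqref{level0} and \eqref{pigeon} show that the differences \eqref{hw} are
$$h=|v_j'-v_j|\,(h_e+o(1))\ \text{ in }C^3(M),\qquad w=a_{v_j}-a_{v'_j}=o(|v_j'-v_j|).$$
Put $D_j:=3C_*|v'_j-v_j|$. For large $j$ the ball of radius $(\log D_j)^2$ is all of $M$, and the two base points have distance less than $\rho_0$. By \eqref{he} we have $\|(h,w)\|\le D_j$ and $\|\Pi(\iota^*h)\|_f\ge D_j/(8C_*)$. This is an unstable comparison of size $D_j\to0$, which contradicts Theorem \ref{growth}, 2).

\medskip
2) By 1), the space $\UU(N\times\rel^k)$ is spanned by $\Ric$ and the tensors $y_i\Ric$. It contains the pull-back of $\UU(N)$, so $\UU(N)=\rel\Ric$. Let $h\in H^1_f(N)$ satisfy $\divf h=0$ and be orthogonal to $\Ric$. By Lemma \ref{linear}, 3), applied to $N$, the tensor $h$ is orthogonal to all eigentensors of $L$ with positive eigenvalue. So the quadratic form of $L$ is non-positive on $h$.

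\medskip
3) Chan, Ma and Zhang \cite[Theorem 1.7 and Corollary 1.4]{CMZ} proved, under exactly this hypothesis, that the limit is homothetic to a compact shrinker $S$, that the flow is of Type I, and that $g^\tau$ converges to $\bar g$ modulo diffeomorphisms as $\tau\to0$. Thus $g$ is modelled on $S$ at every point, and 2) applies with $k=0$.
\end{proof}

\end{document}
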